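\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\B}{\mathsf{B}}
\newcommand{\so}{\mathsf{s}}
\newcommand{\ta}{\mathsf{t}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\half}{\tfrac12}
\newcommand{\tO}{\widetilde\Omega}

\title{Quantization of Lie bialgebroids in quasi-Poisson geometry}
\author{Claude}
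\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the quantization of Lie $\g$-quasi-bialgebras from Lie algebras to Lie algebroids: every Lie $\g$-quasi-bialgebroid whose base carries an invariant connection quantizes to a bialgebroid in the Drinfeld category. For $\g=0$ this is Xu's conjecture that every Lie bialgebroid is quantizable. We also obtain a star product on every $\g$-quasi-Poisson manifold with an invariant connection, which proves a conjecture of Enriquez and Etingof in the case of Drinfeld associators. The hypothesis on the connection cannot be omitted.
\end{abstract}
\maketitle

\section{Introduction}

Lie bialgebroids, introduced by Mackenzie and Xu \cite{MX}, are a common generalization of Lie bialgebras and of Poisson manifolds. These two extreme cases were quantized by Etingof and Kazhdan \cite{EK} and by Kontsevich \cite{K}. Xu \cite[Section 6]{X} conjectured that every Lie bialgebroid is the classical limit of a quantum groupoid, and proved it for regular triangular ones. Calaque \cite{C} removed the regularity assumption. As far as we know the general case has remained open; see \cite{Mo}.

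Both extreme cases have versions in quasi-Poisson geometry \cite{AKM}, where the quantization lives in the Drinfeld category of a Lie algebra $\g$ with a tensor $t\in(S^2\g)^\g$. \v Severa and Valach \cite{SV} quantized Lie $\g$-quasi-bialgebras and $\g$-quasi-Poisson Lie groups, and Pulmann and \v Severa \cite{PS} extended this to Poisson Hopf algebras in infinitesimally braided categories. For manifolds, Enriquez and Etingof \cite[Conjecture 4.6]{EE} conjectured that a quantization exists when the manifold is a principal bundle. The case $t=0$ follows from Dolgushev's equivariant formality theorem \cite{Do}. Halbout \cite{H} treated principal bundles for which the structure trivector is of the form $[r,r]$ with $r\in\bigwedge^2\g$, allowing a deformation of $\g$ and a particular choice of associator.

In this work we quantize every Lie $\g$-quasi-bialgebroid whose base has a $\g$-invariant connection (Theorem \ref{thm:main}). Over a point this is the theorem of \cite{SV} on Lie $\g$-quasi-bialgebras. For $\g=0$ it is Xu's conjecture. For the tangent algebroid it gives a star product on any $\g$-quasi-Poisson manifold with an invariant connection; the action need not be free.

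The proof uses the known case of a point, applied to a large graded Lie bialgebra: the Harrison complex of the Gerstenhaber algebra $\Gamma(\bigwedge A)$. This way of using quantization of Lie bialgebras is due to Tamarkin \cite{T}, and it also underlies \cite{H}. We let the resulting Hopf algebra act on a resolution of $C^\infty(M)$, and recover the bialgebroid as a deformation of $\operatorname{Tor}^{\Gamma(\bigwedge A)}(C^\infty(M),C^\infty(M))$. Lemma \ref{lem:j} adapts an idea of Dolgushev, Tamarkin and Tsygan \cite{DTT}, and products on two-sided bar constructions appear in a related setting in \cite{Sa}. No formality theorem for Hochschild cochains is assumed.

\section{Lie $\g$-quasi-bialgebroids}

Let $\g$ be a finite-dimensional real Lie algebra and $t=t^{ij}e_i\otimes e_j\in(S^2\g)^\g$; we allow $t$ to be degenerate. Define $\phi\in\bigwedge^3\g$ by $\phi(\alpha,\beta,\gamma)=\frac14\alpha([t^\sharp\beta,t^\sharp\gamma])$. If $\g$ acts on an algebra, we write $t(a,b):=t^{ij}(e_ia)(e_jb)$. Gerstenhaber brackets have degree $-1$ and satisfy $[a,bc]=[a,b]c+(-1)^{(|a|-1)|b|}b[a,c]$. We put $X\wedge Y=X\otimes Y-Y\otimes X$, and denote by $\T(M)$ the polyvector fields on $M$.

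\begin{defn}
A \emph{Lie $\g$-quasi-bialgebroid} is a Lie algebroid $A\to M$, with an action of $\g$ by degree $0$ derivations of the Gerstenhaber algebra $\Gamma(\bigwedge A)$, and with an invariant differential $\delta$ of the graded algebra $\Gamma(\bigwedge A)$, such that
\begin{equation}\label{eq:comp}
\delta[a,b]=[\delta a,b]-(-1)^{|a|}[a,\delta b]+(-1)^{|a|}t(a,b).
\end{equation}
\end{defn}

This is the direct extension to algebroids of the definition in \cite{SV} (it is sketched in the source file of that paper; see also \cite{LBS}). For $\g=0$ it is a Lie bialgebroid.

\begin{example}[\cite{LBS}]\label{ex:tangent}
Let $\rho$ be an action of $\g$ on $M$ and set $d_t=\half t^{ij}\rho(e_i)\wedge[\rho(e_j),\cdot]$. The Leibniz rules show that $-d_t$ satisfies \eqref{eq:comp} and that $d_t^2=-[\rho(\phi),\cdot]$. So for any invariant bivector field $\pi$ the operator
$$\delta_\pi=-[\pi,\cdot]-d_t$$
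satisfies \eqref{eq:comp}, and $\delta_\pi^2=[\half[\pi,\pi]-\rho(\phi),\cdot]$. Recall that $(M,\rho,\pi)$ is \emph{$\g$-quasi-Poisson} if $\half[\pi,\pi]=\rho(\phi)$. In this case $(TM,\delta_\pi)$ is a Lie $\g$-quasi-bialgebroid.
\end{example}

\begin{prop}\label{prop:anchor}
The base of a Lie $\g$-quasi-bialgebroid $(A,\delta)$ is $\g$-quasi-Poisson, with
\begin{equation}\label{eq:pi}
\pi(df,dg)=[\delta f,g]+\half t(f,g).
\end{equation}
The anchor $\mathsf a:\Gamma(\bigwedge A)\to\T(M)$ satisfies $\mathsf a\delta=\delta_\pi\mathsf a$.
\end{prop}
\begin{proof}
Equation \eqref{eq:comp} for two functions says that \eqref{eq:pi} is skew-symmetric. By construction $\mathsf a\delta=\delta_\pi\mathsf a$ on functions. For $X\in\Gamma(A)$, Equation \eqref{eq:comp} expresses $[\delta X,f]$ through the values of $\delta$ on functions, and likewise for $\delta_\pi$. Hence $[\mathsf a\delta X-\delta_\pi\mathsf aX,f]=0$ for all $f$, and so $\mathsf a\delta=\delta_\pi\mathsf a$. Finally, $\delta_\pi^2f=\mathsf a\delta^2f=0$ for all $f$ gives $\half[\pi,\pi]=\rho(\phi)$.
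\end{proof}

\section{Braided bialgebroids}

Fix a Drinfeld associator $\Phi$ \cite{D}. The \emph{Drinfeld category} $\mc C$ consists of the $\hbar$-adically complete $\R[[\hbar]]$-modules with an action of $\g$. It has the completed tensor product, the associativity constraint $\Phi(\hbar t^{12},\hbar t^{23})$ and the braiding $\beta=\mathrm{flip}\circ e^{\hbar t/2}$. We suppress the associativity constraint in formulas. Invariant elements braid and associate trivially with everything.

Let $R$ and $U$ be algebras in $\mc C$, and let $R^{op}$ have the product $m\circ\beta$. Suppose that $\so:R\to U$ and $\ta:R^{op}\to U$ are algebra maps with
\begin{equation}\label{eq:st}
m\circ(\ta\otimes\so)=m\circ(\so\otimes\ta)\circ\beta.
\end{equation}
Every left $U$-module $X$, in particular $U$ itself, is then an $R$-bimodule: the left action is given by $\so$, and the right action by $\ta$ composed with $\beta_{R,X}^{-1}$.

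\begin{defn}
A \emph{bialgebroid} in $\mc C$ is $(R,U,\so,\ta)$ as above, with a coalgebra structure $\Delta:U\to U\otimes_RU$, $\epsilon:U\to R$ in $R$-bimodules, such that $\Delta1=1\otimes1$, $\epsilon1=1$, and
$$u\cdot(x\otimes y)=\Delta(u)(x\otimes y),\qquad u\cdot r=\epsilon(u\,\so(r))$$
are well-defined actions of $U$ on $U\otimes_RU$ and on $R$. The first formula uses the braided product of $U\otimes U$.
\end{defn}

For $\g=0$ this is the usual notion, called a Hopf algebroid in \cite{X}. The enveloping algebra $U(A)$ of a Lie algebroid is a cocommutative example over $C^\infty(M)$, with $\so=\ta$ and with primitive $\Gamma(A)$.

A \emph{star product} on a $\g$-manifold $M$ is a product $f*g=fg+\sum_{n\geq1}\hbar^nB_n(f,g)$, with invariant bidifferential operators $B_n$ and with unit $1$, which is associative in $\mc C$. It \emph{quantizes} $\pi$ if $B_1(f,g)-B_1(g,f)=\pi(df,dg)$.

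\begin{defn}
A \emph{quantization} of $(A,\delta)$ is a bialgebroid $U_\hbar$ in $\mc C$ over a star product $R_\hbar=(C^\infty(M)[[\hbar]],*)$, with the following properties. The modules $U_\hbar$ and $U_\hbar\otimes_{R_\hbar}U_\hbar$ are topologically free. Modulo $\hbar$ we get the $\g$-equivariant bialgebroid $U(A)$. For $f\in C^\infty(M)$, and for $X\in\Gamma(A)$ with a lift $\tilde X\in U_\hbar$,
\begin{equation}\label{eq:limit}
\delta f=\frac{\so(f)-\ta(f)}\hbar,\quad \delta X=w-w^{op},\quad\text{where }w=\frac{\Delta\tilde X-\tilde X\otimes1-1\otimes\tilde X}\hbar,
\end{equation}
both fractions being taken modulo $\hbar$.
\end{defn}

For $\g=0$ this is the definition of \cite{X}. Our main result is the following.

\begin{thm}\label{thm:main}
Let $(A,\delta)$ be a Lie $\g$-quasi-bialgebroid over $M$, and suppose that $TM$ has a $\g$-invariant connection. Then $(A,\delta)$ has a quantization for every Drinfeld associator $\Phi$. Its star product quantizes the $\g$-quasi-Poisson structure \eqref{eq:pi}.
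\end{thm}

\begin{cor}[Xu's conjecture]
Every Lie bialgebroid is quantizable.
\end{cor}

\begin{cor}\label{cor:EE}
Every $\g$-quasi-Poisson manifold with an invariant connection is quantized by a star product. This holds in particular if the action integrates to a proper action of a Lie group, for instance for principal bundles.
\end{cor}

The first corollary is the case $\g=0$. The second is the case $A=TM$, together with the fact that a proper action preserves a Riemannian metric. It also covers linear actions, and actions on a Lie group by automorphisms, which preserve the connection making left-invariant fields parallel. It thus includes the existence of the star products of \cite{SV}.

Some hypothesis on the action is needed, as is known from invariant deformation quantization (see \cite{ACMP} and \cite[Section 4]{EE}). Here is a short example.

\begin{example}
Let $M=\R^2$, $\pi=\partial_x\wedge\partial_y$, $t=0$, and let $\g$ be spanned by $\partial_x$, $\partial_y$, $x\partial_y$, $x^2\partial_y$. Suppose that $*$ quantizes $\pi$. For $k=(\xi,\eta)$ put $E_k=e^{\xi x+\eta y}$. Translation invariance gives $E_k*E_{k'}=b(k,k')E_{k+k'}$, where $b=1+O(\hbar)$ has polynomial coefficients. Invariance under the other two fields gives
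$$\eta b_\xi+\eta'b_{\xi'}=0,\qquad\eta b_{\xi\xi}+\eta'b_{\xi'\xi'}=0,$$
whence $b_{\xi\xi}=b_{\xi'\xi'}=0$. So $b(k,k')$ and $b(k',k)$ are both affine in $\xi$. By associativity their ratio is bimultiplicative, hence equal to $e^{c(\xi\eta'-\eta\xi')}$ with $c=\hbar+O(\hbar^2)$. This is impossible. To make $t$ non-degenerate, replace $\g$ by $\g\ltimes\g^*$ with $\g^*$ acting by zero.
\end{example}

\section{Braided Hopf algebras from Gerstenhaber algebras}\label{sec:hopf}

In this section and the next we work in an $\R$-linear, additive, idempotent complete symmetric monoidal category $\mc V$ of graded objects with $\g$-action. We assume that it has countable direct sums, preserved by $\otimes$. We use the notation of elements, with Koszul signs. Morphisms may be power series in $\hbar$, or in $\lambda$ where $\lambda^2=\hbar$. The \emph{reduction} is obtained by setting this parameter to zero. Algebras and coalgebras are taken in the braided deformation of $\mc V$ given by $\Phi$ and $\hbar t$.

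By a \emph{$\g$-Gerstenhaber algebra} we mean a Gerstenhaber algebra $\G$ in $\mc V$ with a differential $d$ which vanishes in the reduction, is a derivation of the product, and satisfies \eqref{eq:comp} with $\hbar t$ in place of $t$. The basic example is $(\Gamma(\bigwedge A),\hbar\delta)$.

Let $V=\G[1]$. The bar construction $\B\G=\bigoplus_{n\geq0}V^{\otimes n}$ consists of words $x_1|\cdots|x_n$ of \emph{length} $n$. It has the deconcatenation coproduct, the shuffle product, and the bar differential determined by $x|y\mapsto-(-1)^{|x|}xy$, with degrees taken in $V$. Its indecomposables form the cofree conilpotent Lie coalgebra $\mf l$ on $V$, with cobracket $\nu$ induced by $\Delta-\Delta^{op}$. Projections to $V$ are denoted by $\pr$.

We regard $\nu$ as a derivation of $\mc S=S^{\geq1}(\mf l[-1])$, with $\nu(x|y)=(-1)^{|x|}xy$. By Koszul duality the inclusion $(\G,0)\subset(\mc S,\nu)$ is a natural homotopy equivalence. In particular:
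\begin{itemize}
\item[$(*)$] an element $x\in\mf l$ is determined by $\pr x$ and $\nu x$, and these can be prescribed arbitrarily provided that the second one is $\nu$-closed.
\end{itemize}
Let $\mu:\mc S\to\G$ be the algebra map extending $\pr$.

\begin{lem}
There are a unique Lie bracket and a unique differential $d$ on $\mf l$, extended to $\mc S$ by the Leibniz rules, such that $\mu$ preserves the brackets, $\nu$ satisfies \eqref{eq:comp} with $\hbar t$, $d\nu+\nu d=0$, and $\mu(\nu+d)=d\mu$. The differential is a derivation of the bracket. The bracket is the sum of a term lowering the length by one and of $\hbar$ times a term preserving it.
\end{lem}
\begin{proof}
We use $(*)$ and induction on the total length. For any skew bracket on $\mf l$, the defect
$$E(a,b)=\nu[a,b]-[\nu a,b]+(-1)^{|a|}[a,\nu b]-(-1)^{|a|}\hbar\,t(a,b)$$
is a biderivation of $\mc S$, and $\nu E(a,b)=-E(\nu a,b)+(-1)^{|a|}E(a,\nu b)$. If $E$ vanishes on shorter pairs, then $\nu E(x,y)=0$ whatever the value of $[x,y]$ is. So there is a unique value with $E(x,y)=0$ and $\pr[x,y]=[\pr x,\pr y]$. The statement about lengths follows from this recursion.

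The Jacobiator commutes with $\nu$: the terms of the forms $t([a,b],c)$ and $[t(a,b),c]$ cancel in the cyclic sum, by invariance of the bracket and the Leibniz rule. It is a triderivation killed by $\mu$, so it vanishes by $(*)$.

Next, define $d$ by $\pr dx=d\pr x-\mu\nu x$ and $\nu dx=-d\nu x$. Both $d^2$ and the failure of $d$ to be a derivation of the bracket commute with $\nu$ up to sign. Both are killed by $\mu$, the second because $\nu$ and the differential of $\G$ satisfy the same relation \eqref{eq:comp}. So both vanish.
\end{proof}

Thus $\mf l$ is a dg Lie $\g$-quasi-bialgebra for the tensor $\hbar t$. We use the quantization theorem of \cite[Theorem 8.1]{SV} in the universal form of \cite[Section 5]{S}; see also \cite[Theorem 5.3]{PS}.

\begin{thm}[\cite{S,SV}]\label{thm:SV}
Let $(\mf l,\nu)$ be a Lie $\g$-quasi-bialgebra in $\mc V$. Then $U\mf l\cong S\mf l$ has a deformation, with a parameter $z$, to a Hopf algebra for the braided structure given by $\Phi$ and $zt$. The unit and the counit are undeformed, and $\Delta-\Delta^{op}=z\nu+O(z^2)$ on $\mf l$. Each component between symmetric powers of the coefficient of $z^n$ is a universal finite combination of compositions of brackets, of permutations, and of $n$ operations $\nu$ or $t$.
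\end{thm}

We recall one feature of the construction. The object $Q=U\mf l$ is a dimodule, i.e.\ it has compatible action and coaction of $\mf l$, and the coaction kills $1$. If $F$ denotes $\mf l$-coinvariants, the Hopf algebra is $F(Q\otimes Q)$, identified with $U\mf l$ by $x\otimes y\mapsto S(x)y$. Its product is
\begin{equation}\label{eq:prod}
F(Q\otimes Q)\otimes F(Q\otimes Q)\cong F(Q\otimes Q\otimes Q)\xrightarrow{F(1\otimes\epsilon\otimes1)}F(Q\otimes Q),
\end{equation}
and it is natural in the first and in the last $Q$.

\begin{prop}\label{prop:H}
For the above $\mf l$ one can set $z=1$. This gives a braided dg Hopf algebra $H(\G)$, functorial in $\G$, with the following properties.
\begin{enumerate}
\item The structure maps do not increase the length, and $V$ is a subcomplex consisting of primitive elements.
\item If $\alpha\in V$ is invariant, the left and right multiplications by $\alpha$ are those of $U\mf l$.
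\item In the reduction there is a natural isomorphism of coalgebras $H(\G)\cong\B\G$. The product is then a sum of universal terms built from the bracket of $\G$, and the differential is a sum of universal terms built from brackets and exactly one product. The terms without brackets are the shuffle product and the bar differential.
\end{enumerate}
\end{prop}
\begin{proof}
The operations $\nu$ and $t$ preserve the total length, and each bracket either lowers it or carries a factor $\hbar$. For a given input and a given order in $\hbar$, the number of brackets and of $t$'s is therefore bounded. So is the number of $\nu$'s, since the output has at most as many factors as letters. This proves convergence and (1). The differential of $\mf l$ extends by naturality.

For (2), the coaction kills $\alpha\in Q$, so right multiplication by $\alpha$ is an endomorphism of the dimodule $Q$. On the first factor of $F(Q\otimes Q)$ it induces, up to sign, the undeformed left multiplication $l_\alpha$. By naturality of \eqref{eq:prod}, the deformed product satisfies $l_\alpha(1)\cdot y=l_\alpha(1\cdot y)$. The right multiplication is treated in the same way.

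For (3), let $p:S\mf l\to\mf l\to V$ be the projection, and let $\Theta:H(\G)\to\B\G$ be the coalgebra map with $\pr\Theta=p$. Suppose first that the bracket of $\G$ is zero. Then the product of $S^a\mf l$ and $S^b\mf l$ is the symmetric product plus terms in $S^{>a+b}\mf l$. So $p$ kills products of elements of the augmentation ideal, and $\Theta$ is an algebra map. On indecomposables it is an endomorphism of the Lie coalgebra $\mf l$ commuting with $\pr$, hence the identity. For the filtrations by powers of the augmentation ideals, both associated graded algebras are $S\mf l$. Thus $\Theta$ is an isomorphism. It preserves the differentials, since both $pd$ and $\pr d\Theta$ equal $-\mu\nu$ composed with the projection to $\mf l$. For a general bracket, all additional terms lower the length, so $\Theta$ is still invertible.
\end{proof}

\section{Construction of bases}\label{sec:bases}

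We call a $\g$-Gerstenhaber algebra a \emph{polyvector algebra} over $R$ if $\G=S_R(L[-1])$ for a graded commutative algebra $R$ and a module $L$, and if the bracket lowers by one the \emph{weight}, i.e.\ the number of factors $L$. By Proposition \ref{prop:H}(3), the reduction of $H=H(\G)$ has an increasing filtration $F_n$ by total weight, with
$$\operatorname{gr}H=\B\G,\qquad F_0H=\B R$$
as dg Hopf algebras. A subscript $+$ means that a new unit is adjoined.

An \emph{equivalence} is a chain homotopy equivalence in $\mc V$. We shall often use the following consequence of the perturbation lemma: a map of complexes with split, exhaustive, non-negative filtrations is an equivalence if its associated graded is one. For example, filtering by length shows that a twisted tensor product $X\otimes_\kappa\B\G\otimes_\kappa Y$ changes by an equivalence when $X$ or $Y$ is replaced along an equivalence of dg algebras. A module is \emph{relatively projective} if it is a summand of some $R\otimes W$. A resolution by such modules which splits in $\mc V$, of a module of the same kind, splits $R$-linearly.

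If $\theta$ is an invariant Maurer--Cartan element of a dg algebra $\A$, i.e.\ $d\theta+\theta^2=0$, then $\A^\theta$ denotes $\A$ with the differential $d_\theta=d+[\theta,\cdot]$. If $\A$ is an $H$-module algebra, applying $h\in H$ to the Maurer--Cartan equation shows that $\kappa(h)=h\cdot\theta-\epsilon(h)\theta$ is a twisting cochain:
$$d_\theta\kappa(h)=\kappa(dh)-(-1)^{|h_{(1)}|}\kappa(h_{(1)})\kappa(h_{(2)}).$$
The twisting cochain $-\pr$ gives the standard equivalence $\Omega\B\G\to\G_+$, where $\Omega$ is the reduced cobar construction.

\begin{defn}
A \emph{base} for a polyvector algebra $\G$ over $R$ is a dg $H(\G)$-module algebra $\A$ with an invariant Maurer--Cartan element $\theta$ of its reduction, such that in the reduction
$$R_+\to\A^\theta,\qquad 1\mapsto1,\quad f\mapsto-f\cdot\theta\quad(f\in R\subset V),$$
is an equivalence.
\end{defn}

This means that the dg algebra map $\Omega\B R\to\A^\theta$ given by $\kappa$ is an equivalence. In particular the cohomology algebra of the reduction is $R_+$. A base restricts along any morphism of polyvector algebras which is the identity on $R$.

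Our bases will be smash products. For a dg coalgebra $C$, let $\tO C$ be the tensor algebra on symbols $\la c\ra$, $c\in C$, of degree $|c|+1$, with
$$d\la c\ra=\la dc\ra-(-1)^{|c_{(1)}|}\la c_{(1)}\ra\la c_{(2)}\ra.$$
If $1\in C$ is closed and group-like then $\theta=\la1\ra$ is Maurer--Cartan. The algebra $(\tO C)^\theta$ is the free product of $\Omega C$ and of $\R\la\theta\ra$, where $d_\theta\theta=\theta^2$. As the second factor is equivalent to $\R$, we have $(\tO C)^\theta\simeq\Omega C$.

Now let $C$ be an $H$-$H_1$-bimodule coalgebra and $W$ a right $H_1$-comodule algebra, with $\g$ acting trivially on $H_1$ and $W$. Then $\tO C$ is a bimodule algebra, and we can form the dg algebra
\begin{equation}\label{eq:smash}
W\ltimes\tO C=W\otimes\tO C,\qquad zw=\pm w_{(0)}\,(z\cdot w_{(1)})\quad(z\in\tO C,\ w\in W).
\end{equation}
It is an $H$-module algebra through the second factor. In the reduction, twisting by $\la1\ra$ turns it into the twisted tensor product $W\otimes_\kappa(\tO C)^\theta$.

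\begin{lem}\label{lem:j}
Let $\mf j=L\otimes\B R\subset H$ consist of the words $X|f_1|\cdots|f_n$ with $X\in L$, $f_i\in R$, $n\geq0$. In the reduction, $\mf j$ is a dg Lie subalgebra of $H$ whose differential is the bar differential. The coproduct of $H$ induces a right coaction of $H$ on the algebra $U\mf j$.
\end{lem}
\begin{proof}
Let $m_n:V^{\otimes n}\to V$ be the components of the differential; $m_n$ contains $n-2$ brackets. The map $m_3$ is a universal combination of $[a,b]c$, $[a,c]b$ and $a[b,c]$, and $d^2=0$ says that it is a Hochschild cocycle. Evaluate the cocycle identity on ordinary polyvector fields, with two adjacent arguments equal to $1$. We get $m_3(1,a,b)=m_3(a,1,b)=m_3(a,b,1)=0$, so all three coefficients vanish. For $n\geq4$ the map $m_n$ vanishes on $F_1H$ for weight reasons. Thus $F_1H$ carries the bar differential, $\mf j$ is a subcomplex, and the projection $p_0:F_1H\to F_0H$ which kills the words of weight one is a map of dg coalgebras.

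For $j\in\mf j$ we have $\Delta j=1\otimes j+j_0\otimes j_1$, with $j_0\otimes j_1\in\mf j\otimes F_0H$. Commutators lower the weight, so $F_0H$ is commutative, $[j,j']\in F_1H$, and
\begin{equation}\label{eq:jj}
\Delta[j,j']=1\otimes[j,j']\pm j_0\otimes[j_1,j']\pm j_0'\otimes[j,j_1']\pm[j_0,j_0']\otimes j_1j_1'.
\end{equation}
We claim that $c(j,j'):=p_0[j,j']$ vanishes. Put $c_1=\pr c$. Applying $\pr p_0\otimes p_0$ to \eqref{eq:jj} gives
$$c(j,j')=\pm c_1(j_0,j_0')\,|\,j_1j_1'.$$
Now $\pr[j,j']$ is a Lie polynomial in the letters of $j$ and $j'$, and it has weight zero only if there are three letters. So $c_1$ is determined by two universal constants:
$$c_1(X|f,Y)=a[X,[Y,f]]+b[Y,[X,f]].$$
We compute them for vector fields and functions on a manifold. As $c$ is a chain map, the pair $(X|f|g,Y)$ yields
$$c_1(X|f,Y)\,g=\pm c_1(fX|g,Y)\pm c_1(X|fg,Y).$$
At a point where $f=g=0$ this reads
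$$0=\pm b\,(Yf)(Xg)\pm(a+b)\bigl((Xf)(Yg)+(Yf)(Xg)\bigr).$$
Hence $a=b=0$ and $c=0$.

Applying $p_0\otimes\mathrm{id}$ to \eqref{eq:jj} now gives $1\otimes[j,j']$. Thus $[j,j']$ has weight one and none of its words starts with a letter from $R$, i.e.\ $[j,j']\in\mf j$. Finally, \eqref{eq:jj} is also the formula for the commutator of $\Delta j$ and $\Delta j'$ in $U\mf j\otimes H$, which gives the coaction.
\end{proof}

\begin{prop}\label{prop:trivial}
Let $\G$ be a polyvector algebra with relatively projective $L$ and with trivial action of $\g$. Suppose that its differential is $d_0+[\alpha,\cdot]$, where $d_0$ is a weight-preserving differential of the Gerstenhaber algebra, $d_0\alpha+\half[\alpha,\alpha]=0$, and both $d_0$ and $\alpha$ vanish in the reduction. Then $\G$ has a base, on which $\g$ acts trivially.
\end{prop}
\begin{proof}
Let $H_1=H(\G,d_0)$, with differential $d$. Its product and coproduct do not depend on the parameter, and $d_0$ acts letter by letter. So Lemma \ref{lem:j} makes $U\mf j$ a dg $H_1$-comodule algebra. By Proposition \ref{prop:H}(2), $\alpha$ is a primitive Maurer--Cartan element of $H_1$, and $H=H(\G)$ is $H_1$ with the differential $d+[\alpha,\cdot]$. Let $C$ be $H_1$ with the differential $x\mapsto dx+\alpha x$. It is a dg $H$-$H_1$-bimodule coalgebra. We set
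$$\A=U\mf j\ltimes\tO C,\qquad\theta=\la1\ra.$$

Filter the reduction of $\A^\theta$ by weight. By the Poincar\'e--Birkhoff--Witt theorem the associated graded is
$$S\mf j\otimes_\kappa(\tO\B\G)^\theta\simeq S\mf j\otimes_\kappa\G_+=S_{R_+}\bigl((\mf j\otimes R_+)\oplus L[-1]\bigr).$$
The differential on the right is a derivation, because $\pr$ kills shuffle products. On the generators it makes $(\mf j\otimes R_+)\oplus L[-1]$ the cone of the bar resolution $L\otimes\B R\otimes R_+\to L$. This cone is $R_+$-linearly contractible, as $L$ is relatively projective. Its symmetric algebra is therefore equivalent to its weight zero part $R_+$, as required.
\end{proof}

\begin{prop}\label{prop:extend}
Let $\G\to\G'$ be a morphism of polyvector algebras, over $R$ and $R'$ respectively, with $\G'=\G\otimes_RR'$. Suppose that $L$ is relatively projective, that $\G$ has a base $(X,\theta_X)$, and that $\g$ acts trivially on $\G$ and on $X$. Then $\G'$ has a base.
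\end{prop}
\begin{proof}
Put $H=H(\G)$ and $H'=H(\G')$. The smash product $X\rtimes H$ is a right $H$-comodule algebra, and $H'$ is an $H'$-$H$-bimodule coalgebra. We set
$$\A=(X\rtimes H)\ltimes\tO H',\qquad\theta=\theta_X+\la1\ra.$$
The subalgebras $X$ and $\tO H'$ commute, so $\theta$ is Maurer--Cartan in the reduction, and there
$$\A^\theta=X^{\theta_X}\otimes_\kappa H\otimes_\kappa(\tO H')^{\la1\ra}.$$
Filter by the total weight of the last two factors. In the associated graded, the left twisting cochain factors through the projection $\B\G\to\B R$, and so through the equivalence $\Omega\B R\to X^{\theta_X}$. The associated graded is thus equivalent to
$$R_+\otimes_\kappa\B\G\otimes_\kappa\G'_+=(R_+\otimes_\kappa\B\G\otimes_\kappa\G_+)\otimes_{R_+}R'_+.$$
The complex in parentheses is the bar resolution of the $\G_+$-module $R_+$. Its terms are relatively projective right $R_+$-modules, so it is $R_+$-linearly equivalent to $R_+$. We get $R'_+$, and these equivalences send $-\la f\ra$ to $f\in R'$.
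\end{proof}

\section{The base of a quasi-Poisson manifold}

The two propositions above suffice when the action is trivial or principal. We reduce the general case to the principal one by multiplying $M$ with a contractible graded group.

\begin{thm}\label{thm:base}
Let $(M,\rho,\pi)$ be a $\g$-quasi-Poisson manifold with an invariant connection, and let $R=C^\infty(M)$. Then $(\T(M),\hbar\delta_\pi)$ has a base $(\A,\theta)$ in the category of $\g$-modules, topologically free over $\R[[\hbar]]$, such that $\theta$ lifts to an invariant Maurer--Cartan element $\tau\in\A$. The cohomology of $\A^\tau$ is $R_+[[\hbar]]$ as a $\g$-module. It contains $R[[\hbar]]$ as an ideal, on which the product is a star product.
\end{thm}

To keep track of differential operators we use the following category $\mc D$. Start with graded pro-vector bundles on $M$, i.e.\ limits of towers of surjections of finite rank bundles. A morphism is a map of sections, each finite rank component of which is a differential operator on some finite rank quotient. The tensor product of $E$ and $E'$ consists of the sections of $E\boxtimes E'$ on the formal neighbourhood of the diagonal in $M\times M$; it represents bidifferential operators. Adjoin a unit object, whose morphisms to $E$ are the sections of $E$ and which receives no non-zero morphisms from bundles. Then adjoin countable direct sums and images of idempotents. The objects of $\mc D$ are such objects with an action of $\g$ by differential operators, and the morphisms are the equivariant ones. Global sections give an additive lax symmetric monoidal functor $\Gamma$ from $\mc D$ to graded $\g$-modules.

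\begin{proof}[Proof of Theorem \ref{thm:base}]
\emph{Step 1: an auxiliary group.}
Let $\mf k=\g\ltimes\g[1]$, and let $q$ be its derivation of degree $1$ mapping $\g[1]$ identically to $\g$. The Gerstenhaber algebra $S(\mf k[-1])=S\g\otimes\bigwedge\g$ with the differential $q$ is the polynomial de Rham complex of $\g^*$. The Euler homotopy shows that its invariant part is acyclic in positive degrees. The element $\phi$ is closed and has zero bracket with invariants. We can therefore solve recursively
$$qr_1=\phi,\qquad qr_k=-\half\sum_{i+j=k-1}[r_i,r_j],\qquad r_k\in(S^k\g\otimes\textstyle\bigwedge^2\g)^\g;$$
the right-hand sides are closed by the Jacobi identity. (This is the equation of the dynamical $r$-matrix of Alekseev and Meinrenken \cite{AM}.) The series $r=\sum_{k\geq1}\lambda^{k+2}r_k$ then satisfies
$$\lambda qr+\half[r,r]=\hbar^2\phi.$$

Let $G\subset K$ be the formal groups of $\g\subset\mf k$, and let $\ell$ denote left-invariant fields on $K$. The derivation $q$ induces a vector field on $K$. Put $P=M\times K$, with the action $\rho_P=\rho+\ell$ of $\g$, and
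$$\alpha=\hbar\pi+\ell(r)+\hbar\psi,\qquad\psi=-\half t^{ij}\ell(e_i)\wedge\rho(e_j).$$
The fusion identity $\half[\psi,\psi]=\rho_P(\phi)-\rho(\phi)-\ell(\phi)$ of \cite{AKM}, and the invariance of $\pi$ and $r$, give
\begin{equation}\label{eq:MC}
\lambda q\alpha+\half[\alpha,\alpha]=\hbar^2\rho_P(\phi).
\end{equation}
As in Example \ref{ex:tangent}, $\T(P)$ is thus a polyvector algebra in $\mc D$, with the differential
$$d=-\lambda q-[\alpha,\cdot]-\hbar d_t,$$
where $d_t$ is formed with $\rho_P$. On the subalgebra $\T(M)$, the term $[\psi,\cdot]$ cancels the part of $d_t$ containing $\ell$. Hence $d$ restricts to $\hbar\delta_\pi$ there.

There are two further symmetries, both fixing $\T(M)$. The Lie algebra $\mf k$ acts by left translations of $K$. It preserves all the structure except $d$, and $[d,u]=-\lambda\,qu$ for $u\in\mf k$. The group $\mathbb Z/2$ acts by $-1$ on $\g[1]$ and on $\lambda$, and it preserves everything.

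\emph{Step 2: a base for $\T(P)$.}
The map $(m,e^\xi\gamma)\mapsto(m\gamma^{-1},\xi,\gamma)$ identifies $P$ with $N\times G$, where $N=M\times\g[1]$. It is given by Taylor series along the orbits, so it induces isomorphisms in $\mc D$. Now $\g$ acts only on the factor $G$. Let $\G=\T(P)^\g$. Since $d_t$ vanishes on invariants, we have morphisms of polyvector algebras
$$\T(N)\longleftarrow\G\longrightarrow\T(P)=\G\otimes_{\mc O(N)}\mc O(P),$$
where $\mc O$ denotes functions. The first two algebras are over $\mc O(N)$ and have trivial $\g$-action. The image of $\rho_P(\phi)$ in $\T(N)$ is zero, so by \eqref{eq:MC} the differential of $\T(N)$ has the form required in Proposition \ref{prop:trivial}, with $d_0=-\lambda q$.

The modules $L$ of $\T(N)$ and of $\G$ are $\mc O(N)\otimes_{C^\infty(M)}\Gamma(E)$, with
$$E=TM\oplus\g[1]\qquad\text{and}\qquad E=TM\oplus\g[1]\oplus\g$$
respectively. In the coordinates $N\times G$, the subalgebra $\g\subset\mf k$ acts on $M$ through $\rho$ and on the constant summands by the adjoint action. The ideal $\g[1]\subset\mf k$ translates $\xi$ and kills $\Gamma(E)$.

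Here we use the invariant connection. To $e\in\Gamma(E)$ assign the formal section whose value at $(x,y)$ is the parallel transport of $e(x)$ along the geodesic from $x$ to $y$. This is a $C^\infty(M)$-linear right inverse in $\mc D$ of the multiplication $C^\infty(M)\otimes\Gamma(E)\to\Gamma(E)$. Thus both modules $L$ are relatively projective, with splittings equivariant under $\mf k$ and $\mathbb Z/2$. For such modules the relative tensor products in $\mc D$ are the usual fibrewise ones, as they represent balanced bidifferential operators.

Proposition \ref{prop:trivial} now gives a base for $\T(N)$. We restrict it to $\G$, and Proposition \ref{prop:extend} gives a base $(\A',\theta)$ for $\T(P)$. The constructions are natural, so $\mf k$, $q$ and $\mathbb Z/2$ act on $\A'$, they fix $\theta$, and again $[d,u]=-\lambda\,qu$. The equivalences of Section \ref{sec:bases} concern only the reductions, and can be carried out in the version of $\mc D$ equivariant under $\mf k$ and $\mathbb Z/2$. So the reduction of $\A'^\theta$ contracts onto $\mc O(P)_+$ by differential operators commuting with $\g$, $\mf k$ and $\mathbb Z/2$.

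\emph{Step 3: invariants.}
Let $\A\subset\Gamma(\A')[[\lambda]]$ be the subalgebra of invariants of $\mf k$ and $\mathbb Z/2$. It is preserved by $d$, since $[d,\mf k]\subset\lambda\mf k$. It is a module algebra over the Hopf algebra $H(\T(M))$ formed in $\g$-modules, which maps to the invariant part of $\Gamma(H(\T(P)))[[\lambda]]$.

If $Y^\pm$ are the even and odd parts of $\Gamma(\A')^{\mf k}$ for $\mathbb Z/2$, then $\A=(Y^+\oplus\lambda Y^-)[[\hbar]]$. The element $\theta$ is Maurer--Cartan modulo $\hbar$, because $\alpha=O(\hbar)$. As $\mc O(P)^{\mf k}=R$, our contraction shows that the subcomplex $\lambda Y^-$ of $(\A/\hbar\A)^\theta$ is contractible, and that the quotient $Y^+$ contracts onto $R_+$. Both contractions are $\g$-equivariant. So $\A$ is a base.

The $\g$-invariants of $\A$ form an ordinary dg algebra, and modulo $\hbar$ its $d_\theta$-cohomology is $R_+^\g$, in degree $0$. The obstructions to lifting $\theta$ lie in degree $2$, so an invariant lift $\tau$ exists.

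Finally, apply the perturbation lemma to the contraction of Step 2, restricted to $\A$, and to the differential $d_\tau$. We get equivariant, mutually inverse equivalences $i:R_+[[\hbar]]\to\A^\tau$ and $p:\A^\tau\to R_+[[\hbar]]$, whose coefficients are differential operators. Bundles do not map to the unit object of $\mc D$, so the product $p(i(f)\,i(g))$ makes $R[[\hbar]]$ an ideal, and it is bidifferential there. Lift the idempotent $1\in R^\g$ to an invariant idempotent $e\in R[[\hbar]]$. Left and right multiplications by $e$ on $R[[\hbar]]$ are idempotent and invertible, so $e$ is a unit of this ideal. After conjugating the product by pointwise multiplication with $e$, the unit becomes $1$.
\end{proof}

\section{Quantization to braided bialgebroids}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $R=C^\infty(M)$, $\G=(\Gamma(\bigwedge A),\hbar\delta)$ and $H=H(\G)$. By Proposition \ref{prop:anchor}, the base $\A$ of Theorem \ref{thm:base} restricts to a base for $\G$.

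\emph{Step 1: a dg bialgebroid.}
The $\A$-bimodules in the category of $H$-modules in $\mc C$ are the modules over an algebra $\U$; for $\g=0$ this construction goes back to Connes and Moscovici \cite{CM}. The algebra $\U$ is generated by $H$, $\so(\A)$ and $\ta(\A)$, with the relations \eqref{eq:st} and
$$h\,\so(a)=\so(h_{(1)}\cdot a)\,h_{(2)},\qquad h\,\ta(a)=\ta(h_{(2)}\cdot a)\,h_{(1)},$$
where the factors are exchanged by $\beta_{H,\A}$ and by $\beta_{\A,H}^{-1}$ respectively. As a module over itself, $\U$ is the free bimodule $\A\otimes H\otimes\A$.

These bimodules form a monoidal category under $\otimes_\A$, with unit $\A$. Hence $\U$ is a dg bialgebroid over $\A$, with $\Delta(u)=u\cdot(1\otimes1)$ and $\epsilon(u)=u\cdot1$. On generators, $\Delta$ is the coproduct of $H$, $\Delta\so(a)=\so(a)\otimes1$ and $\Delta\ta(a)=1\otimes\ta(a)$.

Write $\partial=\so-\ta$. Every $\partial a$ is primitive, and $\partial\tau$ is an invariant Maurer--Cartan element. From now on we give $\U$ the differential $d_\tau=d+[\partial\tau,\cdot]$, which makes it a dg bialgebroid over $\A^\tau$. For $v\in V$ we have
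\begin{equation}\label{eq:dv}
d_\tau v=\hbar\,\delta v-(-1)^{|v|}\partial(v\cdot\tau),
\end{equation}
where functions have degree $-1$ and sections of $A$ have degree $0$.

\emph{Step 2: cohomology.}
Let $\U_n$ be the $n$-th tensor power of $\U$ over $\A$. Modulo $\hbar$ it is the twisted tensor product
$$\A^\theta\otimes_\kappa H\otimes_\kappa\A^\theta\otimes_\kappa\cdots\otimes_\kappa H\otimes_\kappa\A^\theta.$$
Filter it by the total weight of the factors $H$, and denote this filtration by $F$. As in Proposition \ref{prop:extend}, the associated graded is equivalent to the $n$-th tensor power over $R_+$ of
$$\mc K=R_+\otimes_\kappa\B\G\otimes_\kappa R_+.$$
Since $\G_+=\R\times\bigwedge_R\Gamma(A)$ and $\Gamma(A)$ is projective, the cohomology of $\mc K$ is
$$\operatorname{Tor}^{\G_+}(R_+,R_+)=\R\times S_R\Gamma(A).$$
It sits in degree $0$, and $X_1\cdots X_k$ is represented by the shuffle product of the $X_i$. In each weight, $\mc K$ is a bounded above complex of flat $R_+$-modules on either side, with flat cohomology. So the K\"unneth formula applies to its tensor powers.

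It follows that, modulo $\hbar$, the cohomology of $\U_n$ and of each $F_k\U_n$ sits in degree $0$. Therefore the cohomology of $\U_n$ is topologically free and sits in degree $0$. The map from the $n$-th tensor power of $H^0(\U)$ over $H^0(\A^\tau)$ to $H^0(\U_n)$ is an isomorphism, since it is one modulo $\hbar$. The bialgebroid axioms are identities between chain maps, including the actions $\U\otimes\U_2\to\U_2$, $\U_2\otimes(\U\otimes\U)\to\U_2$ and $\U\otimes\A\to\A$. They pass to cohomology, and $H^0(\U)$ is a bialgebroid over $H^0(\A^\tau)$.

Modulo $\hbar$ we have $H^0(F_0\U)=R_+$, and $\so=\ta$ on cohomology. Let $e$ be the unit of the ideal $R_\hbar=R[[\hbar]]$ of $H^0(\A^\tau)$. We shall see in Step 3 that the reduction of $\so(e)$ commutes with generators of the reduction of $H^0(\U)$. An invariant idempotent which is central modulo $\hbar$ is central, and commuting idempotents which agree modulo $\hbar$ are equal. So $\so(e)=\ta(e)$ is central, and
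$$U_\hbar:=\so(e)H^0(\U)$$
is a bialgebroid over $R_\hbar$, with the required freeness properties. This only removes the extra factor $\R$.

\emph{Step 3: the reduction is $U(A)$.}
In this step we work modulo $\hbar$. For $X\in\Gamma(A)$ the element $X\cdot\theta\in\A$ is a cocycle of degree $1$, so $X\cdot\theta=d_\theta a$ for some $a$. By \eqref{eq:dv}, $X+\partial a$ is a cocycle. Its class $\hat X$ is primitive and has counit zero. It is the only class with symbol $X$ and counit zero, because $\epsilon$ is injective on $H^0(F_0\U)$. In particular $X\mapsto\hat X$ is $\g$-equivariant and $\widehat{fX}=\so(f)\hat X$.

By Proposition \ref{prop:H}(2), applied with $\g=0$, commutators in $H$ of elements of $V$ are their brackets. The commutator of $X+\partial a$ and $Y+\partial b$ is thus of the form $[X,Y]+\partial c$, which gives $[\hat X,\hat Y]=\widehat{[X,Y]}$. For $f\in R$ and $u=f\cdot\theta$ we have
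$$X\cdot u=[X,f]\cdot\theta+f\cdot d_\theta a=[X,f]\cdot\theta-d_\theta(f\cdot a)+[u,a].$$
Since $[X+\partial a,\so(u)]=\so(X\cdot u+[a,u])$, this gives $[\hat X,\so(f)]=\so([X,f])$.

We get a filtered algebra map $\R\times U(A)\to H^0(\U/\hbar\U)$. It sends $X_1\cdots X_k$ to a class whose symbol is the shuffle product of the $X_i$. By Step 2 and the Poincar\'e--Birkhoff--Witt theorem for Lie algebroids, it is an isomorphism. It preserves the coproducts, as the $\hat X$ are primitive.

\emph{Step 4: the classical limit.}
For $f\in R$ choose a cocycle $u=-f\cdot\tau+\hbar b$ in $\A^\tau$ lifting the class of $f$. By \eqref{eq:dv},
$$\partial u=-d_\tau f+\hbar(\delta f+\partial b).$$
So $(\so(f)-\ta(f))/\hbar$ reduces to $\widehat{\delta f}$. This is the first identity of \eqref{eq:limit}.

For $X\in\Gamma(A)$ write $\delta X=\sum Y_i\wedge Z_i$ with $Y_i,Z_i\in\Gamma(A)$, and let $h\in\mf l$ be the class of $\sum Y_i|Z_i$. Put $\bar\Delta u=\Delta u-u\otimes1-1\otimes u$. Modulo $\hbar$ we have $dh=-\delta X$, and by Proposition \ref{prop:H}(3)
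$$\bar\Delta h\in\Gamma(A)\otimes\Gamma(A),\qquad\bar\Delta h-\bar\Delta^{op}h=\sum(Y_i\otimes Z_i-Z_i\otimes Y_i).$$
In particular $[\partial\tau,h]\in F_1\U$ modulo $\hbar$. With $a$ as in Step 3, it follows from \eqref{eq:dv} that
$$d_\tau(X+\partial a+\hbar h)=\hbar y,$$
where $y$ reduces to a cocycle of degree $1$ in $F_1\U$. By Step 2 this cocycle is exact in $F_1\U$, and there are no higher obstructions. So $\hat X$ lifts to a cocycle
$$\tilde X=X+\partial a+\hbar(h+b)+O(\hbar^2),\qquad b\in F_1\U.$$
The element $X+\partial a$ is primitive to all orders in $\hbar$. Therefore $w$ is the class of $\bar\Delta(h+b)$, that is,
$$w=\bar\Delta h+X'\otimes1+1\otimes X''+g\in U(A)\otimes_RU(A)$$
for some $X',X''\in\Gamma(A)$ and $g\in R$. The counit axiom shows that $(\epsilon\otimes1)w$ and $(1\otimes\epsilon)w$ lie in $R$, so $X'=X''=0$. Hence $w-w^{op}=\delta X$. Changing the lift $\tilde X$ changes $w$ by a symmetric tensor, so \eqref{eq:limit} holds for every lift.

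It remains to identify the star product. By \eqref{eq:st},
$$[\so(f)-\ta(f),\so(g)]=\so\bigl(f*g-g*f-\tfrac\hbar2t(f,g)\bigr)+O(\hbar^2).$$
By \eqref{eq:limit} the left-hand side is $\hbar\,\so([\delta f,g])+O(\hbar^2)$. Comparing with \eqref{eq:pi}, we see that $*$ quantizes $\pi$.
\end{proof}

\begin{rem}
The action of $\g$ on $R_\hbar$ is undeformed, while on $U_\hbar$ it may be a deformation of the action on $U(A)$. If $M$ is a point and $A=\mf h$, the complex $\mc K$ contracts onto its cohomology $GL(\mf h)$-equivariantly. The perturbation lemma then gives $U_\hbar\cong U\mf h[[\hbar]]$ as $\g$-modules, as in \cite{SV}.
\end{rem}

\begin{rem}
The conjecture of \cite{EE} is stated for an arbitrary $Z\in(\bigwedge^3\g)^\g$. Corollary \ref{cor:EE} proves it for smooth manifolds when $Z$ comes from some $t$, which is the setting of the Drinfeld category; we do not treat other $Z$. Nor do we deform the multiplication of a global quasi-Poisson groupoid, as \cite{SV} does for groups.
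\end{rem}

\begin{thebibliography}{ACMP}
\bibitem[AKM]{AKM} A. Alekseev, Y. Kosmann-Schwarzbach, E. Meinrenken, \emph{Quasi-Poisson manifolds}, Canad. J. Math. 54 (2002), 3--29.
\bibitem[AM]{AM} A. Alekseev, E. Meinrenken, \emph{The non-commutative Weil algebra}, Invent. Math. 139 (2000), 135--172.
\bibitem[ACMP]{ACMP} D. Arnal, J. C. Cortet, P. Molin, G. Pinczon, \emph{Covariance and geometrical invariance in $*$ quantization}, J. Math. Phys. 24 (1983).
\bibitem[C]{C} D. Calaque, \emph{Formality for Lie algebroids}, Comm. Math. Phys. 257 (2005).
\bibitem[CM]{CM} A. Connes, H. Moscovici, \emph{Differentiable cyclic cohomology and Hopf algebraic structures in transverse geometry}, Monogr. Enseign. Math. 38 (2001).
\bibitem[Do]{Do} V. Dolgushev, \emph{Covariant and equivariant formality theorems}, Adv. Math. 191 (2005).
\bibitem[DTT]{DTT} V. Dolgushev, D. Tamarkin, B. Tsygan, \emph{The homotopy Gerstenhaber algebra of Hochschild cochains of a regular algebra is formal}, J. Noncommut. Geom. 1 (2007).
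\bibitem[D]{D} V. Drinfeld, \emph{On quasitriangular quasi-Hopf algebras and on a group that is closely connected with $\mathrm{Gal}(\bar{\mathbb Q}/\mathbb Q)$}, Algebra i Analiz 2 (1990), 149--181.
\bibitem[EE]{EE} B. Enriquez, P. Etingof, \emph{Quantization of Alekseev--Meinrenken dynamical $r$-matrices}, Amer. Math. Soc. Transl. Ser. 2, 210 (2003), 81--98; arXiv:math/0302067.
\bibitem[EK]{EK} P. Etingof, D. Kazhdan, \emph{Quantization of Lie bialgebras, I}, Selecta Math. 2 (1996), 1--41.
\bibitem[H]{H} G. Halbout, \emph{Quantization of $r$-$Z$-quasi-Poisson manifolds and related modified classical dynamical $r$-matrices}, arXiv:0801.2789.
\bibitem[K]{K} M. Kontsevich, \emph{Deformation quantization of Poisson manifolds}, Lett. Math. Phys. 66 (2003).
\bibitem[LB\v S]{LBS} D. Li-Bland, P. \v Severa, \emph{Quasi-Hamiltonian groupoids and multiplicative Manin pairs}, Int. Math. Res. Not. (2011).
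\bibitem[MX]{MX} K. Mackenzie, P. Xu, \emph{Lie bialgebroids and Poisson groupoids}, Duke Math. J. 73 (1994).
\bibitem[Mo]{Mo} K. Morand, \emph{A note on multi-oriented graph complexes and deformation quantization of Lie bialgebroids}, arXiv:2102.07593.
\bibitem[P\v S]{PS} J. Pulmann, P. \v Severa, \emph{Quantization of Poisson Hopf algebras}, arXiv:1906.10616.
\bibitem[Sa]{Sa} P. Safronov, \emph{Poisson reduction as a coisotropic intersection}, Higher Structures 1 (2017).
\bibitem[\v S]{S} P. \v Severa, \emph{Quantization of Lie bialgebras revisited}, Selecta Math. 22 (2016); arXiv:1401.6164.
\bibitem[\v SV]{SV} P. \v Severa, F. Valach, \emph{Lie groups in quasi-Poisson geometry and braided Hopf algebras}, arXiv:1604.07164.
\bibitem[T]{T} D. Tamarkin, \emph{Another proof of M. Kontsevich formality theorem}, arXiv:math/9803025.
\bibitem[X]{X} P. Xu, \emph{Quantum groupoids}, Comm. Math. Phys. 216 (2001); arXiv:math/9905192.
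\end{thebibliography}

\end{document}
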